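\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,mathrsfs,esint,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\W}{\mathrm W}
\newcommand{\Hs}{\mathrm H}
\newcommand{\Leb}{\mathrm L}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dif}{\,\mathrm d}
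\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ample relations and approximation of Sobolev immersions]
{Ample differential relations and approximation of Sobolev immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the approximation of Sobolev maps that are subject to a constraint on their derivatives. Consider an open ample differential relation of order $r$ on a compact manifold of dimension $m>sp$. Apart from some borderline cases, we prove that a uniform solution $u\in\W^{r+s,p}$ is a strong limit of smooth solutions if and only if $D^ru$ is $(\floor{sp},m)$-extendable. It is a weak limit of smooth solutions if and only if $D^ru$ is a weak limit of formal solutions. We also decide when Sobolev solutions exist and when the smooth ones are dense. For instance, when $1<p<m$, smooth immersions are dense among $\W^{2,p}$ immersions of $\Sp^m$ in $\R^{m+1}$ exactly when $\floor p\equiv 2,4,5,6\pmod 8$. The proof performs convex integration at a variable scale, with a cost that is linear in the Sobolev energy.
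\end{abstract}

\maketitle

\section{Introduction}

Given a compact connected Riemannian manifold $\M$ of dimension $m$ without boundary, an integer $n>m$ and $1<p<\infty$, we call \emph{Sobolev immersion} a map $u\in\W^{2,p}(\M;\R^n)$ such that, for some $c>0$,
\begin{equation}\label{eqImmersion}
c|v|\le |Du(x)[v]|\le |v|/c
\quad\text{for almost every $x\in\M$ and every $v\in \mathrm T_x\M$.}
\end{equation}
Conditions of this type describe the admissible maps for curvature energies like the Willmore functional and its analogues in higher dimension \cite{KL,Riviere,MR}. Two questions arise as soon as one wants to compare these maps with the immersions of differential topology.

\begin{question}\label{q1}
Are smooth immersions dense among Sobolev immersions?
\end{question}

\begin{question}\label{q2}
When they are not, which Sobolev immersions can be approximated?
\end{question}

For $p\ge m$, the derivative $Du$ has vanishing mean oscillation, and convolution answers Problem~\ref{q1} by the argument of Schoen and Uhlenbeck~\cite{SU}. For $p<m$ there are topological obstructions.

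\begin{example}
The map $u(te^{i\vartheta})=(te^{2i\vartheta},0)$ from the unit disk to $\mathbb C\times\R$ satisfies \eqref{eqImmersion} and is in $\W^{2,p}$ for $1<p<2$. Along each circle around the origin, $Du$ represents the generator of $\pi_1(\SO(3))$. If smooth immersions converged to $u$ in $\W^{2,p}$, a subsequence of their derivatives would converge uniformly on almost every circle. This is impossible, since these derivatives give contractible loops.
\end{example}

When the constraint bears on the \emph{values} of $u$, both problems are understood. Bethuel~\cite{Bethuel91} and Hang and Lin~\cite{HL} found when smooth maps are dense in $\W^{1,p}(\M;\mathcal N)$, and their theorem has been extended to all orders of smoothness \cite{BPV15,Detaille}. Bousquet, Ponce and Van Schaftingen~\cite{BPV} then identified the closure of smooth maps in $\W^{k,p}(\M;\mathcal N)$. It consists of the $(\floor{kp},m)$-extendable maps, whose generic restrictions to $\floor{kp}$-dimensional skeletons extend up to homotopy.

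These theorems approximate $Du$ by fields of injective linear maps, but not by \emph{derivatives}. Their proofs compose the field with maps that collapse parts of the domain, which destroys the condition $\operatorname{curl}Du=0$. Convex integration~\cite{Gromov} restores that condition, but in its usual form it gives no bound on second derivatives.

The closest earlier results of which we are aware are of two kinds. Gromov and Eliashberg~\cite{GE}, see \cite[\S2.2.1]{Gromov}, approximate arbitrary smooth maps by immersions in $\W^{k,p}$ when $(k-1)p<n-m$ and at least one immersion exists. In this range the local obstruction vanishes. For $\W^{2,2}$ isometric immersions of flat domains in codimension one, density follows from developability \cite{Pakzad,Hornung,LP}.

We answer Problems~\ref{q1} and~\ref{q2} for every $1<p<m$, and more generally for ample relations of any order. Let $V$ be a Euclidean vector bundle over $\M$ with a connection, let $r\ge1$, and let $E=\mathrm S^r\mathrm T^*\M\otimes V$. The symmetrized covariant derivative $D^ru$ of a section $u$ of $V$ is a section of $E$.

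\begin{definition}\label{defRelation}
An open set $\cR\subset E$ is an \emph{ample relation with fiber $\cO$}, where $\cO\subset\R^d$ is open and connected, whenever
\begin{enumerate}[\rm(a)]
\item near each point of $\M$ there are affine isomorphisms $\theta_x\colon E_x\to\R^d$, Lipschitz in $x$, with $\theta_x(\cR_x)=\cO$,
\item the identity of $\cO$ is homotopic to a map whose range is relatively compact in $\cO$,
\item for all $A\in\cR_x$ and $0\ne\xi\in\mathrm T^*_x\M$, the convex hull of the component of $A$ in $\cR_x\cap(A+\xi^{\otimes r}\otimes V_x)$ is the whole affine space $A+\xi^{\otimes r}\otimes V_x$.
\end{enumerate}
\end{definition}

Immersions in $\R^n$ form such a relation, and their fiber retracts by deformation onto the Stiefel manifold $V_m(\R^n)$. Other examples are totally real immersions in $\mathbb C^m$, and $(k-1)$-forms whose exterior derivative has no zeros, for $2\le k\le m-1$.

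Throughout the paper, $\cR$ is an ample relation and
\[
s>0,\qquad 1\le p<\infty,\qquad (s,p)\neq(1,1),\qquad q\coloneqq sp<m,\qquad \ell\coloneqq\floor{q}.
\]
We denote by $\W^{r+s,p}_\cR$ the set of sections $u\in\W^{r+s,p}(\M;V)$ such that $D^ru$ lies almost everywhere in a compact subset of $\cR$. A sequence of sections of $\cR$ is \emph{confined} when all their values lie in one compact subset of $\cR$. A sequence of solutions $(u_j)_{j\in\N}$ is confined when $(D^ru_j)_{j\in\N}$ is. For immersions, this means that \eqref{eqImmersion} holds with $c$ independent of $j$. Let $\Hs^{r+s,p}_\cR$ be the set of $\W^{r+s,p}$ limits of confined sequences of smooth solutions.

Our first two theorems require that
\begin{equation}\label{eqF}
q\notin\N\quad\text{or}\quad \pi_1(\cO)\text{ acts on $\pi_\ell(\cO)$ through a finite group.}
\end{equation}
This holds for every $q$ in the three examples above, whose fibers are simply connected or have the homotopy type of a Lie group. With the notion of extendability from Definition~\ref{defExt}, our main result is the following.

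\begin{theorem}\label{thmStrong}
Assume \eqref{eqF}. For $u\in\W^{r+s,p}_\cR$, the following are equivalent:
\begin{enumerate}[$(i)$]
\item $u\in\Hs^{r+s,p}_\cR$,
\item $D^ru$ is the $\W^{s,p}$ limit of a confined sequence of smooth sections of $\cR$,
\item $D^ru$ is $(\ell,m)$-extendable.
\end{enumerate}
\end{theorem}

The equivalence between $(i)$ and $(ii)$ is an $h$-principle in the Sobolev topology: asking that the approximating fields be derivatives creates no new obstruction. The same holds for weak approximation, although for manifold-valued maps that problem is known to have obstructions that are not topological \cite{Bethuel20,DVS}.

\begin{theorem}\label{thmWeak}
Assume \eqref{eqF}. For $u\in\W^{r+s,p}_\cR$, the following are equivalent:
\begin{enumerate}[$(i)$]
\item $u$ is the $\Leb^p$ limit of a confined sequence of smooth solutions that is bounded in $\W^{r+s,p}$,
\item $D^ru$ is the $\Leb^p$ limit of a confined sequence of smooth sections that is bounded in $\W^{s,p}$.
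\end{enumerate}
\end{theorem}

The next two statements do not need \eqref{eqF}. The first one is the counterpart of Bethuel's theorem on maps with a small singular set.

\begin{theorem}\label{thmR}
Every $u\in\W^{r+s,p}_\cR$ is the $\W^{r+s,p}$ limit of a confined sequence in $\W^{r+s,p}_\cR$ whose terms are smooth outside biLipschitz images of polyhedra of dimension $m-\ell-1$.
\end{theorem}

We say that $\cR$ has the \emph{$\ell$-extension property} when, for every cubication of $\M$ in the sense of Section~\ref{secGeometry}, each continuous section of $\cR$ over the $\ell$-skeleton extends to $\M$.

\begin{theorem}\label{thmDensity}
The set $\W^{r+s,p}_\cR$ is nonempty if and only if $\cR$ has a continuous section over the $\ell$-skeleton of some cubication. One has $\Hs^{r+s,p}_\cR=\W^{r+s,p}_\cR$ if and only if $\cR$ has the $\ell$-extension property.
\end{theorem}

Taking $r=s=1$, we obtain explicit answers for immersions. Density always refers to confined sequences.

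\begin{corollary}\label{corImm}
Let $1<p<m<n$.
\begin{enumerate}[$(i)$]
\item Smooth immersions are dense among Sobolev immersions of\/ $\Sp^m$ in $\R^n$ if and only if $\pi_{\floor p}(V_m(\R^n))\simeq\{0\}$. For $n=m+1$, this means that $\floor p\equiv2,4,5$ or $6\pmod 8$.
\item For $n=m+1$ and $2\le p<3$, they are dense on every $\M$ that has a smooth immersion in $\R^{m+1}$.
\item An orientable $\M$ always has a Sobolev immersion in $\R^{m+1}$ when $p<2$. When $2\le p<4$, it has one if and only if it is spin. When $4\le p<8$, it has one if and only if it is string.
\item If $\M$ is parallelizable and $p=n-m$, smooth immersions are sequentially weakly dense, but not strongly dense.
\end{enumerate}
\end{corollary}

Thus a K3 surface has $\W^{2,p}$ immersions in $\R^5$ for all $1<p<4$, although it has no smooth one. We also note that ampleness cannot be dropped from Theorem~\ref{thmStrong}.

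\begin{example}
Consider on the torus of dimension $m\ge3$ the relation $Du\neq0$ for real functions, which is not ample. Take a Morse function. Near each critical point, replace its quadratic form $Q(x)$ by $f(|x|)\,Q(x/|x|)$, where $f'>0$, $f$ is linear near $0$, and $f(t)=t^2$ farther away. This gives a solution in $\W^{2,p}_\cR$ for $p<m$. For $1<p<m-1$ its derivative is extendable, because $\Sp^{m-1}$ is then $\floor p$-connected. Yet there is no smooth solution.
\end{example}

The proof of Theorem~\ref{thmStrong} has two halves. We first replace $D^ru$ by a section $G$ that varies at a scale $\rho(x)$, in the sense that $|DG|\le C/\rho$ with $\rho$ Lipschitz. The key estimate is that the integral of $\rho^{-q}$, over the set where $G$ differs appreciably from a mollification of $D^ru$, is bounded \emph{linearly} by a tail of the energy. At integer $q$ the natural choice of $\rho$ loses a logarithm, which we recover by shortening necks. We then apply convex integration on a Whitney covering associated to $\rho$. By compactness, rescaled copies of finitely many corrections suffice, and their total $\W^{r+s,p}$ energy is bounded by that same integral.

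We do not treat $\W^{r+1,1}$, nor the closure problems when \eqref{eqF} fails, nor closed relations such as isometric immersions. Theorem~\ref{thmWeak} reduces the weak approximation problem to the one without differential constraint, and does not solve the latter.

Section~\ref{secFuglede} defines extendability and proves that it is necessary. Sections~\ref{secGeometry} and~\ref{secConvex} contain the two halves of the construction. The theorems are proved in Section~\ref{secProofs}, and Corollary~\ref{corImm} in Section~\ref{secImm}.

\subsubsection*{Notational conventions}
We imbed $E$ isometrically in a trivial bundle $\M\times\R^N$, so that sections are maps into $\R^N$. The distance between $A\in E_x$ and $A'\in E_y$ is $d(x,y)+|A-A'|$. For $K\subset E$, the set $K_\delta$ is the closed $\delta$-neighborhood of $K$ in $E$. The segment between two points of one fiber is $[A,A']$. Homotopies of sections take place in $\cR$. Since $\cR\to\M$ is a fiber bundle, the existence of a continuous extension from a subcomplex is invariant under homotopy.

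\section{Fuglede maps and extendability}\label{secFuglede}

We adapt the genericity by composition of \cite{BPV} to sections of $\cR$. Instead of $\mathrm{VMO}$ homotopy classes we use mollifications, together with one explicit detector that serves for all $s$ and $p$.

Fix a finite atlas with frames of $V$, a subordinate partition of unity and a mollifier. For a section $F$ of $V$ or $E$ and small $t>0$, let $F_t$ be obtained by convolution at scale $t$ in each chart, followed by gluing with the partition of unity. For a bounded Borel section $F$ of $E$, set $\sigma=\min\{s,1\}$ and
\[
g_F(y)=\sup_{t>0}\frac1t\biggl(\fint_{B_t(y)}|F-F(y)|\biggr)^{1/\sigma}.
\]
From the formula of the convolution,
\begin{gather}
|D_xF_t|+|\partial_tF_t|\le C/t,\label{eqLip}\\
|F_t(x)-F(y)|\le C_\kappa\bigl((t\,g_F(y))^\sigma+t\bigr)\quad\text{whenever $d(x,y)\le\kappa t$,}\notag
\end{gather}
with constants depending on a bound for $|F|$. A point where $g_F$ is finite is a Lebesgue point of $F$. Hence, given a compact set $K\subset\cR$ and $\kappa,\delta>0$, there is $\epsilon>0$ such that every $F$ with values in $K$ almost everywhere satisfies
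\begin{equation}\label{eqGood}
t\le\epsilon,\quad t\,g_F(y)\le\epsilon,\quad d(x,y)\le\kappa t
\quad\Longrightarrow\quad
F(y)\in K,\quad \dist(F_t(x),F(y))\le\delta .
\end{equation}

In a chart, $D^r$ equals $\partial^r$ up to terms of lower order. By iterating the Sobolev imbedding, each $u\in\W^{r+s,p}_\cR$ thus belongs to $\W^{r,\infty}$. The derivatives of $u$ of order less than $r$ are Lipschitz, so convolution changes them by $O(t)$. Therefore
\begin{equation}\label{eqComm}
|D^r(u_t)-(D^ru)_t|\le Ct\qquad\text{and}\qquad|D(D^r(u_t))|\le C/t,
\end{equation}
with $C$ depending on $u$. Moreover, $u_t\to u$ in $\W^{r+s,p}$.

\begin{lemma}\label{lemDetector}
If $F\in\W^{s,p}$ is bounded, then $\int_\M g_F^q\le C\norm{F}_{\W^{s,p}}^p$, where $C$ depends on $F$ only through an upper bound for $|F|$.
\end{lemma}

\begin{proof}
For $s<1$, Jensen's inequality gives
\[
g_F(y)^q\le C\int_\M\frac{|F(x)-F(y)|^p}{d(x,y)^{m+sp}}\dif x .
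\]
For $s\ge1$ we have $q>1$, and $g_F$ is bounded almost everywhere by a multiple of the maximal function of $|DF|$. We conclude by the maximal theorem and the Gagliardo--Nirenberg inequality $\norm{DF}_{\Leb^q}^q\le C\norm F_{\Leb^\infty}^{q-p}\norm F_{\W^{s,p}}^p$, see \cite{BM}.
\end{proof}

Below, a polytope $Y$ of dimension $m$ is the union of the $m$-simplices of a finite simplicial complex, and $Y^\ell$ is its $\ell$-skeleton. The next definition is modeled on \cite[Chapter~8]{BPV}.

\begin{definition}\label{defExt}
Let $F\in\W^{s,p}$ take its values in a compact subset of $\cR$. We say that $F$ is \emph{$(\ell,m)$-extendable} if there is a summable Borel function $w\colon\M\to[0,+\infty]$ with the following property. For every polytope $Y$ of dimension $m$ and every Lipschitz map $\gamma\colon Y\to\M$ with $\int_{Y^\ell}w\circ\gamma\dif\cH^\ell<\infty$, and for all sufficiently small $t$, the map $F_t\circ\gamma|_{Y^\ell}$ extends to a continuous lifting $Y\to\cR$ of $\gamma$.
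\end{definition}

\begin{proposition}\label{propNec}
If a confined sequence of smooth sections $(F^j)_{j\in\N}$ converges to $F$ in $\W^{s,p}$, then $F$ is $(\ell,m)$-extendable.
\end{proposition}

\begin{proof}
Let $K\subset\cR$ be a compact set containing all the values, and take $\delta$ with $K_{2\delta}\subset\cR$. Passing to a subsequence, we may assume that $\sum_j\norm{F^j-F}^p_{\W^{s,p}}<\infty$. Let $g=\max\{g_F,\sup_jg_{F^j}\}$. Since $g^q\le Cg_F^q+C\sum_jg^q_{F^j-F}$, the function $w=g^q$ is summable by Lemma~\ref{lemDetector}.

Take $\gamma$ as in Definition~\ref{defExt}. Let $\epsilon$ be given by \eqref{eqGood}, with $\kappa$ a Lipschitz constant of $\gamma$. If $t\le1$ and $g\circ\gamma>\epsilon/t$ on a ball of radius $t$ in $Y^\ell$, then the integral of $w\circ\gamma$ on that ball is at least $c\epsilon^qt^{\ell-q}$. This cannot happen for small $t$. When $\ell<q$ the bound tends to infinity, and when $\ell=q$ it contradicts the absolute continuity of the integral.

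By \eqref{eqGood}, there is thus $t_0>0$ such that $F_t\circ\gamma$ and all $F^j_t\circ\gamma$ map $Y^\ell$ into $K_\delta$ for $t\le t_0$. Fix such a $t$. As $F^j_t\to F_t$ uniformly, $F_t\circ\gamma$ is homotopic on $Y^\ell$ to $F^j_t\circ\gamma$ for $j$ large. Letting the mollification parameter decrease to $0$, it is then homotopic to $F^j\circ\gamma$, which is defined on all of $Y$.
\end{proof}

\section{Sections of bounded geometry}\label{secGeometry}

The goal of this section is to replace a Sobolev section of $\cR$ by one that varies at a controlled scale. The differential constraint plays no role yet.

Fix finitely many compact sets whose interiors cover $\M$, each carrying a trivialization $\theta$ from Definition~\ref{defRelation}. A \emph{cubication of size $\eta$} is a biLipschitz homeomorphism $\gamma\colon X\to\M$, where $X\subset\R^a$ is a finite union of $m$-dimensional faces of the grid $\eta\Z^a$, such that each face is sent into one of these compact sets. We identify $X$ with $\M$ through $\gamma$, and write $X^j$ for the $j$-skeleton.

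\begin{proposition}\label{propGeometry}
Given a compact set $K\subset\cR$, there are $\epsilon,\delta,\Lambda>0$ and a compact set $K'\subset\cR$ with the following property. Let $F\in\W^{s,p}$ have values in $K$, and let $\eta\le\epsilon$ with $1/\eta\in\N$. Then there exist a $\Lambda$-Lipschitz function $\rho\colon\M\to[0,\Lambda\eta]$, a locally Lipschitz section $G$ over $U=\{\rho>0\}$ with values in $K'$, and a Borel set $W\subset U$, such that $\rho|DG|\le\Lambda$ and
\begin{enumerate}[$(i)$]
\item $\displaystyle\int_W\rho^{-q}\le\Lambda\int_{\{g_F>\epsilon/\eta\}}g_F^q+\Lambda\eta$,
\item if $x\in U\setminus W$, $A\in E_x$ and $|A-F_\eta(x)|\le\delta$, then $[A,G(x)]\subset K'$,
\item $\M\setminus U$ is contained in a biLipschitz image of a polyhedron of dimension $m-\ell-1$.
\end{enumerate}
One can take $U=\M$ if $\cR$ has the $\ell$-extension property, and also if \eqref{eqF} holds and $F$ is $(\ell,m)$-extendable.
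\end{proposition}

We build $G$ and $\rho$ first on an $\ell$-skeleton and then on larger faces. We say that $(G,\rho)$ has \emph{bounded geometry} on $X^j$ when $G$ takes its values in a fixed compact subset of $\cR$ and, on each face,
\[
0\le\rho\le C\eta,\qquad|D\rho|\le C,\qquad\rho|DG|\le C .
\]
In the proof of Proposition~\ref{propGeometry}, constants and ``fixed'' compact sets do not depend on $F$ or $\eta$. We write $g=g_F$.

\subsection{Adaptive smoothing on a generic skeleton}
A smooth triangulation gives a biLipschitz homeomorphism between $\M$ and a subcomplex of a simplex $\{x\in[0,1]^a:\sum x_i=1\}$. Projecting radially onto $\{\max x_i=1\}$, we obtain a union $X$ of $m$-faces of $[0,1]^a$ and a biLipschitz homeomorphism $\Phi\colon X\to\M$. We subdivide $X$ by the grid $\eta\Z^a$.

Imbed $\M$ in a Euclidean space. For $\xi$ in a small ball, let $\tau_\xi(x)$ be the point of $\M$ nearest to $x+\xi$. These maps are uniformly biLipschitz diffeomorphisms of $\M$. By the coarea formula, see \cite[Section~5.2]{BPV}, every Borel function $w\ge0$ satisfies
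\begin{equation}\label{eqTransversal}
\fint w(\tau_\xi(x))\dif\xi\le C\int_\M w\quad\text{for every $x\in\M$.}
\end{equation}

Define a weight $\omega$ on $X^\ell$ by $\omega=1$ if $q>\ell$. If $q=\ell$, take $\omega=\log(4\eta/b)$, where $b=\dist(\cdot,X^{\ell-1})$. In both cases $\int_{X^\ell}\omega\le C\eta^{\ell-m}$. By \eqref{eqTransversal}, for a set of $\xi$ of positive measure the cubication $\gamma=\tau_\xi\circ\Phi$ satisfies
\begin{equation}\label{eqI}
I\coloneqq\int_{X^\ell\cap\{g>\epsilon/\eta\}}\omega\,g^q\dif\cH^\ell\le C\eta^{\ell-m}\int_{\{g>\epsilon/\eta\}}g^q .
\end{equation}
If $F$ is $(\ell,m)$-extendable, almost every $\xi$ is admissible in Definition~\ref{defExt} for the barycentric subdivision of $X$. We then choose $\xi$ so that, in addition, $F_t|_{X^\ell}$ extends to a section of $\cR$ over $X$ for all small $t$.

Fix $\delta$ with $K_{2\delta}\subset\cR$. Take $\epsilon$ as in \eqref{eqGood}, where $\kappa$ is $\sqrt m$ times a common Lipschitz constant of the maps $\tau_\xi\circ\Phi$. We call a pair $(x,t)\in X^\ell\times(0,\eta]$ \emph{good} if $t\,g(y)\le\epsilon$ for some $y\in X^\ell$ with $|x-y|\le t$, and \emph{bad} otherwise. At good pairs, $F_t(x)\in K_\delta$.

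For each $j\ge0$, take a maximal $2^{-j}\eta/20$-separated subset of the bad pairs with $2^{-j-1}\eta<t\le2^{-j}\eta$. Let $P\subset\R^{a+1}$ be the union of these subsets. Every bad pair is within $t'/10$ of some $(y',t')\in P$, so
\begin{equation}\label{eqFar}
\dist((x,t),P)>t/9\quad\Longrightarrow\quad(x,t)\text{ is good.}
\end{equation}

For $(y,t)\in P$, the set $X^\ell\cap B_t(y)$ has measure at least $ct^\ell$ and is contained in $\{g>\epsilon/t\}$. For each $j$, these sets have bounded overlap. If $q=\ell$, we also have $b\le2\max\{t,b(y)\}$ on $B_t(y)$. Summing $t^{-q}$ over the dyadic scales $t>\epsilon/g(x)$, we find
\begin{equation}\label{eqCount}
\sum_{(y,t)\in P}t^{\ell-q}\le CI,
\qquad\text{and}\qquad
\sum_{(y,t)\in P}\log\frac{2\eta}{\max\{t,b(y)\}}\le CI\quad\text{if $q=\ell$.}
\end{equation}
In particular, $P$ is finite. For $x\in X^\ell$, we now set
\[
\Delta(x)=\dist((x,0),P),\qquad\rho(x)=\min\{\eta,\Delta(x)/2\},\qquad G(x)=F_{\rho(x)}(x),
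\]
with $\Delta=+\infty$ if $P$ is empty, and $W_\ell=\{\Delta<2\eta\}$. By \eqref{eqFar}, all pairs $(x,t)$ with $t\le\rho(x)$ are good. Hence $G$ is homotopic to $F_t|_{X^\ell}$ for small $t$. By \eqref{eqLip}, the pair $(G,\rho)$ has bounded geometry. When $q>\ell$,
\[
\int_{W_\ell}\rho^{-q}\le2^q\sum_{z=(y,t)\in P}\ \int_{X^\ell\cap B_{2\eta}(y)}\frac{\dif\cH^\ell(x)}{|(x,0)-z|^q}\le C\sum_{(y,t)\in P}t^{\ell-q},
\]
and then
\begin{equation}\label{eqSkeleton}
\int_{W_\ell}\rho^{-q}\dif\cH^\ell\le CI .
\end{equation}

\subsection{Shortening of necks}
When $q=\ell$, an isolated point $(y,t)$ of $P$ contributes $\log(\eta/t)$ to the integral in \eqref{eqSkeleton}, and we must modify the construction.

\begin{lemma}\label{lemNeck}
If $q=\ell$, one can modify $(G,\rho)$ inside $W_\ell$, keeping $\rho>0$ and bounded geometry, so that \eqref{eqSkeleton} holds. Under assumption \eqref{eqF}, the homotopy class of $G$ is preserved.
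\end{lemma}

Counting bad points in the upper half-space goes back to Bourgain, Brezis and Mironescu~\cite{BBM}, and was used by Van Schaftingen~\cite{VS} to decompose homotopy classes. Integrals like the one in Step~2 below are familiar in mesh generation \cite{MPS}.

\begin{proof}
\emph{Step 1: Clusters.}
For each nonempty set $Z\subset P$, choose a point $(y_Z,t_Z)\in Z$ and let
\[
r_Z=\max_{z\in Z}|z-(y_Z,0)|,\qquad
R_Z=\min\bigl\{b(y_Z),\dist((y_Z,0),P\setminus Z)\bigr\}.
\]
We call $Z$ a \emph{cluster} if $R_Z\ge10^4r_Z$. Then $B_Z=\{x\in X^\ell:|x-y_Z|\le R_Z/10\}$ is a Euclidean ball inside one $\ell$-face, and it is contained in $W_\ell$. The \emph{neck} of $Z$ is $N_Z=\{x\in B_Z:|x-y_Z|\ge10r_Z\}$. On it,
\begin{equation}\label{eqNeck}
0.45\,|x-y_Z|\le\rho(x)\le0.55\,|x-y_Z| .
\end{equation}

Let $Z\ne Z'$ be clusters with $B_Z\cap B_{Z'}\ne\emptyset$ and $R_{Z'}\le R_Z$. Every point of $Z'$ is within $R_Z/5+r_{Z'}<R_Z$ of $(y_Z,0)$, so $Z'\subset Z$. Using a point of $Z\setminus Z'$, we get $R_{Z'}\le2r_Z$. Therefore
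\begin{equation}\label{eqNested}
B_{Z'}\subset\{x:|x-y_Z|\le2r_Z\}.
\end{equation}
It follows that the necks are pairwise disjoint. Two clusters are also either disjoint or nested, so there are at most $2\#P$ of them.

\emph{Step 2: The integral outside the necks is at most $CI$.}
Let $x\in W_\ell$ lie in no neck. Write $\Delta=\Delta(x)$, let $z=(y,t)\in P$ be nearest to $(x,0)$, and let $\alpha=10^3$. We claim that one of the following holds:
\begin{enumerate}[(a)]
\item $\Delta\le\alpha t$,
\item $b(y)\le\alpha\Delta$,
\item $\Delta/\alpha<|z-z'|\le\alpha\Delta$ for some $z'\in P$.
\end{enumerate}
Otherwise, the set $Z=\{z'\in P:|z'-z|\le\Delta/\alpha\}$ satisfies
\[
r_Z\le3\Delta/\alpha,\qquad R_Z\ge\alpha\Delta/2,\qquad\Delta/2\le|x-y_Z|\le2\Delta .
\]
It would be a cluster whose neck contains $x$.

For a given $z$, the points $x$ of type (a) contribute at most $C$ to the integral of $\rho^{-\ell}$, because $t\le\Delta\le\alpha t$. Those of type (b) satisfy $\max\{t,b(y)\}/\alpha\le|(x,0)-z|\le2\eta$, and they contribute at most $C\log(2\eta/\max\{t,b(y)\})$.

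For type (c), order $P$ as $z_1,z_2,\dots$ so that each $z_i$ with $i\ge2$ is a point farthest from $\{z_1,\dots,z_{i-1}\}$. Call $\beta_i$ that distance, and let $\beta_1=+\infty$. The numbers $\beta_i$ do not increase. Put $h=|z-z'|$, and let $k$ be the last index with $\beta_k\ge h/3$. The points $z$ and $z'$ are within $h/3$ of two distinct elements of $\{z_1,\dots,z_k\}$. The later of the two, say $z_i$, satisfies $h/3\le\beta_i\le2h$ and $|z_i-z|\le2h$. Hence $\rho(x)$ is comparable to $\beta_i$, and $|(x,0)-z_i|\le C\beta_i\le C'\eta$. Each index $i$ thus accounts for a contribution of at most $C$. We conclude with \eqref{eqCount}.

\emph{Step 3: Making $G$ radial in the necks.}
On each $\ell$-face we use one trivialization $\theta$, and regard $G$ and $F_t$ as maps into $\R^d$. At good pairs, their values lie in a fixed compact set $L\subset\cO$. Fix a cluster, drop the index $Z$, and take $y_Z$ as the origin.

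Let $x\in N$, $0\le\lambda\le1$ and $0.45|x|\le t\le0.55|x|$. The pair $(\lambda x,t)$ is at distance at least $t-r>t/9$ from $Z$, and at least $R-2|x|\ge8|x|$ from $P\setminus Z$. It is therefore good by \eqref{eqFar}.

Take a radial cutoff $\zeta$ supported in $N$, equal to $1$ for $20r\le|x|\le R/20$, with $|D\zeta|\le C/|x|$. We replace $\rho$ and $G$ on $N$ by
\[
\widetilde\rho=(1-\zeta)\rho+\zeta|x|/2
\qquad\text{and}\qquad
\widetilde G(x)=F_{\widetilde\rho(x)}\bigl((1-\zeta(x))x\bigr).
\]
By \eqref{eqNeck} and \eqref{eqLip}, the new pair has bounded geometry. Multiplying $\zeta$ by a parameter in $[0,1]$ gives a homotopy to the old section. After doing this in all the necks, we have $\rho(x)=|x|/2$ and $G(x)=c(|x|)$ for $20r\le|x|\le R/20$, where $c$ is a path in $L$.

\emph{Step 4: Shortening.}
Each point of $L$ can be joined to a base point of $\cO$ by a path of bounded length in a fixed compact set. Hence the endpoints of $c$ are joined by a path $\widehat c$ of bounded length in a fixed compact set. Under \eqref{eqF}, we insert in $\widehat c$ one of finitely many loops, so that $\widehat c$ and $c$ induce the same isomorphism between the groups $\pi_\ell(\cO)$ based at the endpoints. Parametrize $\widehat c$ at constant speed on $[R/40,R/20]$, and let $\mu=R/(800r)$. We replace $(G,\rho)$ by
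\[
\begin{cases}
\bigl(G(x/\mu),\ \mu\rho(x/\mu)\bigr)&\text{if $|x|\le R/40$,}\\
\bigl(\widehat c(|x|),\ |x|/2\bigr)&\text{if $R/40\le|x|\le R/20$.}
\end{cases}
\]
The restriction of $G$ to $\{|x|\le20r\}$ is constant on the boundary, so it defines an element of $\pi_\ell(\cO)$. On $\{|x|\le R/20\}$, the old and the new maps represent the transports of this element along $c$ and $\widehat c$. Under \eqref{eqF}, they are thus homotopic relative to the boundary.

We perform this operation on all clusters, the innermost first, which is possible by \eqref{eqNested}. A dilation changes neither the bounds on $|D\rho|$ and $\rho|DG|$ nor the integral of $\rho^{-\ell}$. The constants therefore do not accumulate, and each shortened neck contributes at most $C$ to the integral. Step~2 and the bound $\#P\le CI$ now give \eqref{eqSkeleton}. Finally, $\rho\le C\eta$, since $\rho$ is Lipschitz and unchanged on $X^{\ell-1}$.
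\end{proof}

\subsection{Thickening and shrinking}
We fill the larger faces by homogeneous extension, as in \cite{Bethuel91,HL}, and extend the scale together with the section.

\begin{lemma}\label{lemCone}
Let $(G,\rho)$ have bounded geometry on the $\ell$-skeleton of a cubication, with $\rho>0$, and let $W_\ell\subset X^\ell$ be a Borel set. Then $\rho$ extends to $X$, and $G$ to $U=\{\rho>0\}$, with bounded geometry. The set $X\setminus U$ is a polyhedron of dimension $m-\ell-1$, and there is a Borel set $W\subset U$ such that
\[
\int_W\rho^{-q}\le C\eta^{m-\ell}\int_{W_\ell}\rho^{-q}\dif\cH^\ell+\eta .
\]
For every $x\in U\setminus W$, there is $y\in X^\ell\setminus W_\ell$ with $|x-y|\le\sqrt m\,\eta$ and $|G(x)-G(y)|\le C\eta$. If $G$ extends continuously to a section of $\cR$ over $X$, one can have $U=X$ instead.
\end{lemma}

\begin{proof}
We proceed by induction on $j=\ell+1,\dots,m$. Let $Q$ be a $j$-face. We take its center as the origin and work in a trivialization. For $y\in\partial Q$ and $0<\lambda\le1$, set
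\begin{equation}\label{eqCone}
G(\lambda y)=G(y),\qquad\rho(\lambda y)=\lambda\rho(y),\qquad\rho(0)=0 .
\end{equation}
Let $\lambda y\in W_j$ if and only if $y\in W_{j-1}$. Bounded geometry is preserved, and since $q<j$,
\[
\int_{W_j\cap Q}\rho^{-q}\dif\cH^j\le C\eta\int_0^1\lambda^{j-1-q}\dif\lambda\int_{W_{j-1}\cap\partial Q}\rho^{-q}\dif\cH^{j-1}.
\]
We sum over $Q$ and take $W=W_m$. The zero set of $\rho$ is the dual skeleton of $X^\ell$. The point $y$ of the statement is the iterated radial projection of $x$. The error $C\eta$ comes from the Lipschitz dependence of $\theta_x$ on $x$.

Assume now that $G|_{X^{j-1}}$ has a continuous extension $\overline G$ to $X$, and that $\rho>0$ on $X^{j-1}$. By Definition~\ref{defRelation}(b), the map $\overline G|_Q$ is homotopic relative to $\partial Q$ to a map $G_Q$ with values in a fixed compact subset of $\cO$. Indeed, one applies the deformation of $\cO$ to $\overline G$, and adds a collar filled with the tracks of the boundary values. Enlarging this compact set slightly, we may assume that $G_Q$ is Lipschitz, and that $G_Q(\lambda y)=G(y)$ for $\lambda\ge1/2$.

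Let $\rho_Q(\lambda y)=\max\{c_Q,(2\lambda-1)\rho(y)\}$, where $c_Q>0$ is so small that $c_Q\le\rho$ on $\partial Q$ and $c_Q|DG_Q|\le1$. The pair $(G_Q,\rho_Q)$ has bounded geometry and agrees with $(G,\rho)$ on $\partial Q$.

Given $0<\mu<1$, we use \eqref{eqCone} outside $\mu Q$. Inside $\mu Q$ we use $\bigl(G_Q(x/\mu),\mu\rho_Q(x/\mu)\bigr)$, and we add $\mu Q$ to $W_j$. This adds $\mu^{j-q}\int_Q\rho_Q^{-q}$ to the integral, which is as small as we wish for small $\mu$. The new section on $X^j$ is homotopic to $\overline G|_{X^j}$. It thus extends to $X$, and the induction continues.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propGeometry}]
Apply Lemma~\ref{lemCone} to the pair constructed on $X^\ell$. In the two cases singled out in the proposition, $G|_{X^\ell}$ extends continuously, and we take $U=\M$. Assertion $(i)$ follows from \eqref{eqI} and \eqref{eqSkeleton}, and $(iii)$ is part of the lemma.

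To prove $(ii)$, let $x\in U\setminus W$, and let $y\in X^\ell\setminus W_\ell$ be given by the lemma. Then $G(y)=F_\eta(y)$, and the pair $(y,\eta)$ is good. Thus $\eta\,g(y')\le\epsilon$ at some point $y'$ within $2\sqrt m\,\eta$ of both $x$ and $y$. We may assume that $\epsilon$ was chosen so that \eqref{eqGood} holds with $2\kappa$. Then $F_\eta(x)$ and $F_\eta(y)$ are within $\delta$ of $F(y')\in K$. For small $\epsilon$, the point $G(x)$ is within $C\eta\le\delta$ of $F_\eta(y)$. Both $A$ and $G(x)$ are therefore within $2\delta$ of $F(y')$, and $[A,G(x)]\subset K_{2\delta}$.
\end{proof}

\section{Convex integration at a variable scale}\label{secConvex}

We now turn a section of bounded geometry into a solution, at a cost given by the integral of $\rho^{-q}$.

\begin{proposition}\label{propConvex}
Given a compact set $K\subset\cR$ and $\Lambda>0$, there are $\rho_0,C>0$ and a compact set $K'\subset\cR$ with the following property. Let $\rho\colon\M\to[0,\rho_0]$ be $\Lambda$-Lipschitz. Let $G$ and $H$ be locally Lipschitz sections of $E$ over $U=\{\rho>0\}$ such that
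\[
G\in K,\qquad|H|\le\Lambda,\qquad\rho|DG|+\rho|DH|\le\Lambda .
\]
Let $W\subset U$ be a Borel set with $\int_W\rho^{-q}<\infty$ and $[H,G]\subset K$ on $U\setminus W$. Then there is $\varphi\in\W^{r+s,p}(\M;V)$, smooth in $U$, such that $H+D^r\varphi$ has values in $K'$ and is homotopic to $G$ over $U$, and
\[
|\varphi|\le C\rho^r,\qquad\norm\varphi^p_{\W^{r+s,p}}\le C\int_W\rho^{-q}.
\]
\end{proposition}

We use the following case of Gromov's relative $h$-principle for open ample relations. See \cite[\S2.4.3]{Gromov} and \cite{Spring}, or \cite[Chapter~18]{EM} for $r=1$. Here $\nu$ is the rank of $V$, and $\R^d$ is identified with $\mathrm S^r(\R^m)^*\otimes\R^\nu$.

\begin{theorem}[Gromov]\label{thmGromov}
Let $B\subset\R^m$ be an open ball, and let $\mathcal P\subset B\times\R^d$ be an open set whose fibers satisfy Definition~\textup{\ref{defRelation}(c)}. Let $\Gamma$ be a continuous section of $\mathcal P$ that vanishes near a relatively closed set $A\subset B$. Then there are $\psi\in\mathrm C^\infty(B;\R^\nu)$ vanishing near $A$ and a homotopy from $\Gamma$ to $\partial^r\psi$ through sections of $\mathcal P$ that vanish on $A$.
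\end{theorem}

This statement is qualitative. We make it uniform by reducing to finitely many models, a device used for instance by Tukia and V\"ais\"al\"a~\cite{TV}. On a small geodesic ball, we work in normal coordinates with a radially parallel frame of $V$.

\begin{lemma}\label{lemLocal}
Given a compact set $K\subset\cR$ and $\Lambda>0$, there are $\lambda_0>0$, a compact set $K'\subset\cR$ and a finite set $\mathscr F\subset\mathrm C^\infty_c(B^m_2;\R^\nu\times\R^d)$ with the following property. Let $B\subset\M$ be a ball of radius $\lambda\le\lambda_0$. Let $G$ and $H$ be $\Lambda/\lambda$-Lipschitz sections over $\overline{3B}$, with $G\in K$ and $|H|\le\Lambda$. Assume that $[H,G]\subset K$ on a closed set $A\subset\overline{3B}$. Then, for some $(\psi,\Gamma)\in\mathscr F$, the sections
\[
H'=H+D^r\bigl(\lambda^r\psi(\cdot/\lambda)\bigr)\qquad\text{and}\qquad G'=G+\Gamma(\cdot/\lambda)
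\]
satisfy $G'\in K'$ on $\overline{3B}$ and $[H',G']\subset K'$ on $A\cup\overline B$. Moreover, $G'$ is homotopic to $G$ relative to the complement of $2B$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemLocal}]
Rescale $\overline{3B}$ to $\overline{B}{}^m_3$. A configuration consists of the center $x_0$, orthonormal frames at $x_0$, the radius $\lambda$, and the rescaled $G$, $H$ and $A$. The maps $G$ and $H$ are bounded and Lipschitz with a fixed constant. We also allow $\lambda=0$, in which case the constraints refer to the fiber $K_{x_0}$. For uniform and Hausdorff convergence, the configurations form a compact space.

Consider a configuration with $\lambda=0$. We have $[H,G]\subset\cR_{x_0}$ in a neighborhood of $A$. Moving $G$ along these segments with a cutoff, we deform it into a map $\widetilde G$ that equals $H$ near $A$. Apply Theorem~\ref{thmGromov} on $B^m_3$ to $\widetilde G-H$, with the fibers $\mathcal P_y=\cR_{x_0}-H(y)$. We obtain a smooth map $\psi_1$ vanishing near $A$, and a homotopy $G_t$ in $\cR_{x_0}$ from $G$ to $H+\partial^r\psi_1$. On $A\cap B^m_3$, we have $G_t\in[H,G]$.

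Let $\chi\in\mathrm C_c^\infty(B^m_2;[0,1])$ equal $1$ near $\overline B{}^m_1$, and set
\[
\psi=\chi\psi_1,\qquad\Gamma_t(y)=G_{t\chi(y)}(y)-G(y).
\]
Then
\[
G+\Gamma_t\in\cR_{x_0}\ \text{ on $\overline B{}^m_3$ for $0\le t\le1$,}
\qquad
[H+\partial^r\psi,G+\Gamma_1]\subset\cR_{x_0}\ \text{ on $A\cup\overline B{}^m_1$.}
\]
These conditions are open, so we may assume that $\Gamma_t$ is smooth, still with $\Gamma_0=0$ and compact support in $B^m_2$.

After rescaling, $D^r(\lambda^r\psi(\cdot/\lambda))=\partial^r\psi+O(\lambda)$. Hence the same $\psi$ and $\Gamma_t$ work for all configurations close to the given one, with values in one compact subset of $\cR$. Finitely many such neighborhoods cover the configurations with $\lambda=0$. By compactness, they also cover those with $\lambda\le\lambda_0$, for some $\lambda_0>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propConvex}]
Fix $\delta$ with $K_\delta\subset\cR$. Let $c>0$ be small in terms of $\Lambda$ and $\delta$. Take a maximal family of points $x_i\in U$ such that the balls of centers $x_i$ and radii $c\rho(x_i)/5$ are disjoint. Let $B_i$ be the ball of center $x_i$ and radius $\lambda_i=c\rho(x_i)$.

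Since $\rho$ is Lipschitz, the balls $B_i$ cover $U$. The closed balls $\overline{3B_i}$ form a locally finite family in $U$, and two of them that meet have comparable radii. We can therefore divide them into $J$ classes of pairwise disjoint balls, with $J$ depending only on $\M$.

Call $i$ \emph{active} if $3B_i\subset W$. If $i$ is not active, then $[H,G]\subset K$ at some point of $3B_i$. For small $c$ and $\rho_0$, this implies that $[H,G]\subset K_\delta$ on $\overline{B_i}$. Let $A_0$ be the union of these closed balls.

For $k=1,\dots,J$, we apply Lemma~\ref{lemLocal} on all active balls of class $k$. We use the current sections $G$ and $H$, and the set $A=A_{k-1}\cap\overline{3B_i}$. We then obtain $A_k$ by adding the balls $\overline{B_i}$ to $A_{k-1}$. The corrections come from a finite set, and neighboring radii are comparable. The assumptions of the lemma thus hold again at the next step, with a larger compact set and a larger constant, both depending only on $K$, $\Lambda$ and $k$. We choose $\rho_0$ small enough for these $J$ applications.

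At the end, $A_J=U$, and $H$ has become $H+D^r\varphi$, where $\varphi=\sum\varphi_i$ runs over the active indices. Each $\varphi_i=\lambda_i^r\psi_i(\cdot/\lambda_i)$ is supported in $2B_i$, and the $\psi_i$ belong to a fixed finite set. At every point of $U$, the segment from $H+D^r\varphi$ to the final $G$ lies in a fixed compact subset of $\cR$. This gives the assertions on the values and on the homotopy. Clearly $|\varphi|\le C\rho^r$.

By scaling, $\norm{\varphi_i}^p_{\W^{r+s,p}}\le C\lambda_i^{m-q}$. At most $J$ of the sections $\varphi_i$ have a given point in their support. At most $2J$ of them thus contribute to the Gagliardo integrand at a given pair of points. The series therefore converges in $\W^{r+s,p}(\M;V)$, and
\[
\norm\varphi^p_{\W^{r+s,p}}\le C\sum_{i\text{ active}}\lambda_i^{m-q}\le C\int_W\rho^{-q}.
\]
In the last inequality we used that the active balls $\frac15B_i$ are disjoint subsets of $W$.
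\end{proof}

\section{Approximation of Sobolev solutions}\label{secProofs}

The four theorems of the Introduction now follow from Propositions~\ref{propGeometry} and~\ref{propConvex}.

\begin{proof}[Proofs of Theorems~\ref{thmStrong} and~\ref{thmR}]
In Theorem~\ref{thmStrong}, $(i)$ trivially implies $(ii)$, and $(ii)$ implies $(iii)$ by Proposition~\ref{propNec}.

Let $u\in\W^{r+s,p}_\cR$ and $F=D^ru$. For small $\eta$, take $G$, $\rho$, $U$ and $W$ from Proposition~\ref{propGeometry}, and let $H=D^r(u_\eta)$. By \eqref{eqComm}, we have $|H-F_\eta|\le\delta$ and $\rho|DH|\le C$. In view of Proposition~\ref{propGeometry}$(ii)$, we may apply Proposition~\ref{propConvex} with a compact set and a constant that do not depend on $\eta$.

The section $v_\eta=u_\eta+\varphi$ is smooth in $U$, whose complement is negligible. On $U$, the values of $D^rv_\eta$ lie in a compact subset of $\cR$ independent of $\eta$. Moreover,
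\[
\norm{v_\eta-u}^p_{\W^{r+s,p}}\le C\norm{u_\eta-u}^p_{\W^{r+s,p}}+C\int_{\{g_F>\epsilon/\eta\}}g_F^q+C\eta .
\]
The right-hand side tends to zero by Lemma~\ref{lemDetector}. This proves Theorem~\ref{thmR}. If \eqref{eqF} holds and $F$ is $(\ell,m)$-extendable, we can take $U=\M$. Hence $(iii)$ implies $(i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmWeak}]
The imbedding $\W^{r+s,p}\subset\W^{r,p}$ is compact, so $(i)$ implies $(ii)$.

Conversely, let $(F^j)_{j\in\N}$ be a sequence as in $(ii)$. Each $F^j$ is smooth, hence $(\ell,m)$-extendable. By Lemma~\ref{lemDetector}, the integrals $\int_\M g_{F^j}^q$ are bounded. Given a small $\eta$, let $H=D^r(u_\eta)$. By \eqref{eqComm}, we can choose $j$ so large that $|H-F^j_\eta|\le\delta$. Apply Proposition~\ref{propGeometry} to $F^j$, and then Proposition~\ref{propConvex}. We obtain a confined family of smooth solutions $u_\eta+\varphi$ with $\norm\varphi_{\W^{r+s,p}}\le C$ and $|\varphi|\le C\eta^r$.
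\end{proof}

For Theorem~\ref{thmDensity}, we need to know that every formal singularity is carried by a solution.

\begin{lemma}\label{lemRealize}
Let $G$ be a continuous section of $\cR$ over the $\ell$-skeleton of a cubication. Then there is $u\in\W^{r+s,p}_\cR$, smooth near $X^\ell$, such that $D^ru|_{X^\ell}$ is homotopic to $G$.
\end{lemma}

\begin{proof}
We may assume that $G$ is Lipschitz. Let $\rho$ be a small positive constant on $X^\ell$, and let $W_\ell=X^\ell$. The extension \eqref{eqCone} does not increase the maximum of $\rho$, and its bounded geometry is uniform as this constant tends to zero. It gives $W=U$ and $\int_U\rho^{-q}<\infty$. It now suffices to take $u=\varphi$ in Proposition~\ref{propConvex}, with $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDensity}]
If $u\in\W^{r+s,p}_\cR$, the construction in Section~\ref{secGeometry} gives a section over an $\ell$-skeleton. The converse is Lemma~\ref{lemRealize}.

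If $\cR$ has the $\ell$-extension property, we can take $U=\M$ in the proof of Theorem~\ref{thmR}, which gives density.

Conversely, assume density, and let $G$ be a section over the $\ell$-skeleton of a cubication $\gamma$. Take $u$ from Lemma~\ref{lemRealize}. By Proposition~\ref{propNec}, $D^ru$ is $(\ell,m)$-extendable. By \eqref{eqTransversal}, the map $\tau_\xi\circ\gamma$ is admissible in Definition~\ref{defExt} for arbitrarily small $\xi$. Since $D^ru$ is continuous near $\gamma(X^\ell)$, the map $D^ru\circ\tau_\xi\circ\gamma|_{X^\ell}$ extends to a lifting of $\tau_\xi\circ\gamma$. We lift the homotopy $\tau_{t\xi}\circ\gamma$, prescribing $D^ru\circ\tau_{t\xi}\circ\gamma$ on $X^\ell$. This shows that $D^ru|_{X^\ell}$ extends to $\M$, and then so does $G$.
\end{proof}

\begin{remark}
Theorems~\ref{thmStrong}, \ref{thmWeak} and~\ref{thmR} also apply to relations that involve derivatives of lower order. Let $\mathcal S\subset\mathrm J^rV=\mathrm J^{r-1}V\oplus E$ be open, and assume that it satisfies Definition~\ref{defRelation} over its projection to $\mathrm J^{r-1}V$. Let $j^ru$ take its values in a compact subset of $\mathcal S$. Since $j^{r-1}u$ is Lipschitz,
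\[
\cR=\{A\in E_x: x\in\M,\ (j^{r-1}u(x),A)\in\mathcal S\}
\]
is an ample relation. If $v_k\to u$ in $\Leb^p$ and $D^rv_k$ is uniformly bounded, then $j^{r-1}v_k\to j^{r-1}u$ uniformly. Such a sequence is thus eventually confined in $\mathcal S$ if and only if it is eventually confined in $\cR$.
\end{remark}

\section{Density of immersions}\label{secImm}

It remains to make the topological conditions explicit.

\begin{proposition}\label{propSphere}
Assume that $\ell\ge1$ and that $\cR$ has a continuous section over $\M$. The $\ell$-extension property implies that $\pi_\ell(\cO)\simeq\{0\}$. For $\M=\Sp^m$, the converse holds.
\end{proposition}

\begin{proof}
If $\pi_\ell(\cO)\not\simeq\{0\}$, modify a global section inside one $\ell$-face by a nontrivial class. The result does not extend over an adjacent $(\ell+1)$-face.

Let now $\M=\Sp^m$ and $\pi_\ell(\cO)\simeq\{0\}$. Since $\ell<m$, the skeleton $X^\ell$ is contractible in $\Sp^m$, so $\cR$ is trivial over it. Moreover, $X^\ell$ has the homotopy type of a wedge of $\ell$-spheres. All sections over $X^\ell$ are thus homotopic, and they all extend.
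\end{proof}

\begin{proof}[Proof of Corollary~\ref{corImm}]
By polar decomposition, the immersion relation retracts fiberwise by deformation onto the bundle of linear isometries $\mathrm T_x\M\to\R^n$, whose fiber is $V_m(\R^n)$.

$(i)$ Apply Theorem~\ref{thmDensity} and Proposition~\ref{propSphere}. For $n=m+1$, the fiber is $\SO(m+1)$, and its homotopy groups of degree $\ell\le m-1$ are stable. By Bott periodicity~\cite{Bott}, for $\ell\ge1$ they vanish exactly when $\ell\equiv2,4,5,6\pmod8$.

$(ii)$ The bundle of isometries is a principal $\SO(m+1)$-bundle. It has a section, so it is trivial. Since $\pi_1(\SO(m+1))=\Z_2$ and $\pi_2(\SO(m+1))=0$, maps $X^2\to\SO(m+1)$ are classified by $H^1(X^2;\Z_2)=H^1(\M;\Z_2)$. As $\dim\M=m$, each such class comes from a map $\M\to\R\mathrm P^m$. The standard inclusion $\R\mathrm P^m\subset\SO(m+1)$ is an isomorphism on $\pi_1$. Hence the $2$-extension property holds.

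$(iii)$ Since $\M$ is orientable, a section over $X^\ell$ exists if and only if $\mathrm T\M\oplus\R$ is trivial over $X^\ell$. For $\ell\le7$ and $\ell<m$, the only obstructions are $w_2$, when $\ell\ge2$, and the spin class $p_1/2$, when $\ell\ge4$. Restriction to $X^\ell$ is injective on cohomology of degree at most $\ell$. We conclude by Theorem~\ref{thmDensity}.

$(iv)$ The manifold $V_m(\R^n)$ is $(p-1)$-connected and $\pi_p(V_m(\R^n))\ne0$. Strong density fails by Proposition~\ref{propSphere}. In a global orthonormal frame, write $Du=QS$, where $Q\in\W^{1,p}(\M;V_m(\R^n))$ and $S\in\W^{1,p}$ is bounded, symmetric and uniformly positive. By Haj\l asz's theorem~\cite{Hajlasz} for $(p-1)$-connected targets, $Q$ is the $\Leb^p$ limit of smooth maps $Q_j\colon\M\to V_m(\R^n)$ that are bounded in $\W^{1,p}$. Let $S_j$ be mollifications of $S$. The sequence $(Q_jS_j)_{j\in\N}$ satisfies Theorem~\ref{thmWeak}$(ii)$.
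\end{proof}

\begin{example}
For totally real immersions of $\Sp^m$ in $\mathbb C^m$, the fiber retracts onto $\mathrm U(m)$, and the Whitney sphere gives a global section. By Proposition~\ref{propSphere} and Bott periodicity, for $1<p<m$ the smooth ones are dense among those of class $\W^{2,p}$ exactly when $\floor p$ is even.
\end{example}

\end{document}
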